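\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mf}{\mathfrak}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\bs}{\backslash}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ad}{Ad}
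\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Relative trace formulae without truncation]{Coarse expansions of relative trace formulae without truncation: Fourier--Jacobi and Bessel periods in arbitrary corank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a coarse relative trace formula for any two periods built from a reductive subgroup, a nilpotent orbit and a theta function. It holds for all Schwartz test functions, on a reductive group or a finite cover. Under a positivity condition, one invariant differential operator makes every term an absolutely convergent integral of an untruncated kernel, and every term is an invariant distribution. This applies to Liu's relative trace formulae in every corank, and to the Gan--Gross--Prasad periods on orthogonal, symplectic and metaplectic groups. In corank zero we recover the distributions of Boisseau, Lu and Xue.
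\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The conjectures of Gan, Gross and Prasad~\cite{GGP} relate Bessel and Fourier--Jacobi periods on classical groups to central $L$-values. Extending the approach of Jacquet and Rallis, Liu~\cite{Liu} attached a pair of relative trace formulae (RTFs) to $\U(n)\times\U(m)$, for every value of the corank $n-m$. The integrals defining them diverge. One therefore needs a coarse RTF: a regularization, valid for all test functions, which can be expanded both over cuspidal data and over geometric invariants.

In corank one this was achieved by Zydor~\cite{Zyd1}, and for Schwartz functions by Beuzart-Plessis, Chaudouard and Zydor~\cite{BPCZ}. In corank zero it is the main result of Boisseau, Lu and Xue~\cite[Theorems~6.7 and~8.7]{BLX1}. In the sequels~\cite{BLX2,BLX3} they prove the unitary Fourier--Jacobi conjecture, reaching higher corank through Eisenstein series in the corank zero formula. These constructions, like that of Chaudouard and Li~\cite{CL} for the Guo--Jacquet formula, use a truncation designed for the case at hand.

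Some results are available in greater generality. Getz and Hahn~\cite{GH} prove a general RTF under the local restrictions of a simple trace formula. Zydor~\cite{Zyd2} regularizes periods of automorphic forms over reductive subgroups, and leaves the corresponding RTF aside. Sakellaridis~\cite{Sak} defines the geometric terms without truncation for a reductive group acting on a smooth affine variety, provided there is no critical exponent; he does not treat the spectral side. To our knowledge there is no general coarse RTF, and none for Liu's formulae in arbitrary corank or for the symplectic--metaplectic periods.

This paper improves the coarse RTFs of~\cite{BLX1} in two ways.
\begin{enumerate}
\item We prove the coarse RTF for an arbitrary pair of periods of the kind described below. The subgroups need not be reductive, and the group may be a cover.
\item For a class containing all Gan--Gross--Prasad periods, we show that truncation is unnecessary: every test function is equivalent, for all invariant distributions, to one for which the naive formula converges.
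\end{enumerate}

\subsection{Periods}\label{ss:periods}
By restriction of scalars we may work over $\Q$, with adeles $\bA$ and a nontrivial character $\psi$ of $\Q\bs\bA$. Let $G$ be a connected reductive group. Let $\wt G$ be a finite central cover of $G(\bA)$ with a splitting over $G(\Q)$, for instance $G(\bA)$ itself. For a reductive subgroup $H$, write $\wt H$ for the preimage of $H(\bA)$ and $[H]=H(\Q)\bs\wt H$. Fix a nondegenerate invariant symmetric form $\langle-,-\rangle$ on the Lie algebra $\fg$.

Let $(\mathsf e,\mathsf h,\mathsf f)$ be a rational $\mf{sl}_2$-triple in $\fg$, possibly zero. Let $\fg_j$ be the $j$-eigenspace of $\ad\mathsf h$, and put $\zeta(X)=\langle\mathsf f,X\rangle$. The form $\zeta([X,Y])$ makes $\fg_1$ a symplectic space. A \emph{period datum} $\cD$ on $G$ consists of
\begin{itemize}
\item such a triple, and a connected reductive subgroup $H$ centralizing it;
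\item a symplectic representation $S$ of $H$, for which we put $W=\fg_1\oplus S$;
\item a continuous homomorphism $\iota:\wt H\to\Mp(W)$ lifting the action on $W$, and equal to the canonical splitting on $H(\Q)$.
\end{itemize}
Here $\Mp(W)$ is the metaplectic extension of $\Sp(W)(\bA)$ by the unit circle. If $W=0$, then $\iota$ is a unitary automorphic character.

Put $N=\exp\fg_{\ge1}$, $R=N\rtimes H$ and $\wt R=N(\bA)\rtimes\wt H$. The map $\exp X\mapsto(X_1,\zeta(X))$, where $X_1$ is the component in $\fg_1$, is a homomorphism from $N$ to the Heisenberg group of $W$. We obtain a Weil representation $\omega$ of $\wt R$, with an $R(\Q)$-invariant theta functional $\theta$. The period attached to $\cD$ is
\[
 \int_{[H]}\int_{[N]}\varphi(nh)\,\theta(\omega(nh)\phi)\rd n\rd h .
\]

Let $A$ be a maximal split torus of $H$ and $\fa$ its real Lie algebra. For a representation $V$ of $A$ and $\lambda\in\fa$, let $|V|(\lambda)$ be the sum of the absolute values of the eigenvalues of $\lambda$ on $V$. The \emph{exponent} of $\cD$ is the function
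\begin{equation}\label{eq:beta}
 \beta(\lambda)=\tfrac14\bigl(|\fg_0|(\lambda)+|W|(\lambda)-2|\fh|(\lambda)\bigr),\qquad\lambda\in\fa .
\end{equation}

\subsection{The relative trace formulae}\label{ss:results}
From now on $\cD$ is a period datum on $\bG=G\times G$, with the cover $\wt G\times\wt G$. The symbols $H,N,W,\fa,\beta,\dots$ refer to it, and $\bg$ is the Lie algebra of $\bG$. The main example is the product $\cD_1\times\cD_2$ of two data on $G$.

The space of test functions is the Schwartz space $\cS=\cS(\wt G)\widehat\otimes\,\omega$, whose elements we view as functions on $\wt G$ with values in $\omega$. An element $r=(r_1,r_2)$ of $\wt R$ acts by $(rf)(g)=\omega(r)f(r_1^{-1}gr_2)$. Let $\fX$ be the set of cuspidal data of $\wt G$. For $v\in\cS(\wt G)$, let $K_v=\sum_{\chi\in\fX}K_{v,\chi}$ be the automorphic kernel, a function on $[\bG]$. For $f=v\otimes\phi$ put
\[
 k_f(h)=\int_{[N]}K_v(nh)\theta(\omega(nh)\phi)\rd n,\qquad
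 k_{f,\chi}(h)=\int_{[N]}K_{v,\chi}(nh)\theta(\omega(nh)\phi)\rd n .
\]
These definitions extend to $\cS$ by continuity.

There is also a geometric decomposition $k_f=\sum_{\alpha\in\cA}k_{f,\alpha}$, attached to any \emph{geometric model} (Definition~\ref{def:model}). One may always take for $\cA$ the classes in $G(\Q)$ separated by the $R$-invariant regular functions. For Fourier--Jacobi periods there is a finer choice, which involves the variables of the Weil representation. Below, the symbol $\bullet$ is a cuspidal datum $\chi$, a class $\alpha$, or empty.

In Section~\ref{s:prelim} we construct a smooth height function $\hgt$ on $[H]$ and an explicit nonzero polynomial $b$, given by~\eqref{eq:b}. Neither depends on $f$ or $\bullet$.

\begin{theorem}\label{thm:A}
Let $\cD$ be any period datum on $G\times G$, and let $f\in\cS$.
\begin{enumerate}
\item The integral $Z_\bullet(f,\sigma)=\int_{[H]}k_{f,\bullet}(h)\hgt(h)^{-\sigma}\rd h$ converges absolutely for $\Re\sigma$ large, and $b(\sigma)Z_\bullet(f,\sigma)$ extends to an entire function.
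\item Let $J_\bullet(f)$ be the constant term of the Laurent expansion of $Z_\bullet(f,\sigma)$ at $\sigma=0$. Then
\[
 \sum_{\chi\in\fX}J_\chi(f)=J(f)=\sum_{\alpha\in\cA}J_\alpha(f).
\]
Both $\sum_\chi|J_\chi(f)|$ and $\sum_\alpha|J_\alpha(f)|$ are continuous seminorms on $\cS$.
\item If $k_{f,\bullet}$ is integrable on $[H]$, its integral is $J_\bullet(f)$.
\end{enumerate}
\end{theorem}

In this generality $J_\bullet$ may depend on $\hgt$ and need not be invariant. Let $\Delta\subset\fa$ be the set of elements whose two components are conjugate under $G(\Q)$. We call $\cD$ \emph{positive} if $\beta>0$ on $\Delta\setminus\{0\}$. The condition is modelled on the strong temperedness of~\cite{SV}. Let $\cZ(\fh)$ be the center of the complex enveloping algebra of $\fh$, and let $\epsilon$ be its character on the trivial representation.

\begin{theorem}\label{thm:B}
Assume that $\cD$ is positive. There is an explicit $z\in\cZ(\fh)$ with $\epsilon(z)=1$ such that the following holds for every $f\in\cS$.
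\begin{enumerate}
\item The functions $\sum_\chi|k_{zf,\chi}|$ and $\sum_\alpha|k_{zf,\alpha}|$ are rapidly decreasing on $[H]$.
\item We have $J_\bullet(f)=\int_{[H]}k_{zf,\bullet}(h)\rd h$.
\item The distribution $J_\bullet$ is $\wt R$-invariant. It is the only continuous $\wt H$-invariant linear form on $\cS$ which equals the integral of $k_{f,\bullet}$ whenever that function is rapidly decreasing. In particular it is independent of $\hgt$ and of $z$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:C}
Theorem~\ref{thm:B} applies, over any number field and in any corank, to
\begin{enumerate}
\item the product of a Bessel or Fourier--Jacobi datum of~\cite{GGP} with its complex conjugate, on unitary, special orthogonal or symplectic--metaplectic groups;
\item Liu's Bessel and Fourier--Jacobi RTFs on general linear groups.
\end{enumerate}
For Liu's two Fourier--Jacobi RTFs in corank zero, the resulting spectral and geometric distributions are those of~\cite[Theorems~6.7 and~8.7]{BLX1}.
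\end{theorem}

Thus the formula in Theorem~\ref{thm:B}(2) also gives a new expression for the distributions of~\cite{BLX1}. We do not compare different RTFs or compute fine spectral expansions, and we claim no new case of the Gan--Gross--Prasad conjecture. The linear RTF recently proposed by Mao and Wan~\cite{MaoWan} for the orthogonal case involves exceptional theta functions, and is not covered here.

\subsection{The regularization}
We study $k_f$ along one ray $\exp(s\mu)$ at a time, where $\mu\in\fa$ and $s\to\infty$. If $\mu\notin\Delta$, it decays faster than any exponential. If $\mu\in\Delta$, it is a single exponential up to such an error, and its growth exceeds the decay of the Haar measure by $e^{s\beta(\mu)}$. The same holds for the family $(k_{f,\chi})_\chi$, viewed as one function with values in $\ell^1(\fX)$.

These exponentials are annihilated by an element of $\cZ(\fh)$. Positivity guarantees that this element does not vanish on the trivial representation, so it can be normalized to preserve integrals. Without positivity, the factor $\hgt^{-\sigma}$ moves the exponents and the same argument gives a meromorphic continuation. The uniform boundedness principle and the compactness of the sphere of directions pass from rays to the whole of $[H]$. No compatibility between different rays has to be checked, and this is why no combinatorics of parabolic subgroups appears.

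Several ingredients are borrowed. Regularization by a central differential operator is due to Kudla and Rallis~\cite{KR}, for theta integrals. The continuation in $\sigma$ imitates Bernstein's method~\cite{Ber}. Fans and their exponents are used in~\cite{Sak,Zyd2}. Our estimates for $K_{v,\chi}$ are variants of those in~\cite[Section~2.10]{BPCZ}; we prove them directly in order to include covers. The group $N$ is handled by root exchange~\cite[Section~7.1]{GRS}, arranged along the deformation of Whittaker pairs of Gomez, Gourevitch and Sahi~\cite{GGS,GGKPS}. The passage from the total distribution to its geometric expansion is the cutoff argument of~\cite[Proposition~3.27]{BLX1}.

\subsection{Organization of the paper}
Section~\ref{s:notation} fixes notation. Section~\ref{s:prelim} contains the basic estimates and the regularized integral. The asymptotics along rays are proved in Section~\ref{s:asymp}. Sections~\ref{s:spec} and~\ref{s:geom} establish the two expansions, and with them Theorems~\ref{thm:A} and~\ref{thm:B}. Theorem~\ref{thm:C} is proved in Section~\ref{s:GGP}.

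\section{Notation and conventions}\label{s:notation}

\subsection{General notation}
We write $B=\ell^1(\fX)$ and denote its norm by $|\cdot|$. A function of $s\ge0$ with values in $B$ or $\C$ is \emph{negligible} if it is $O(e^{-rs})$ for every $r$.

\subsection{Groups}
Covers are as in~\cite[I.1]{MW}. For a unipotent subgroup $U$ we identify $U(\bA)$ with its canonical lift, and give $[U]=U(\Q)\bs U(\bA)$ volume one. Other Haar measures are fixed arbitrarily. Exponentials of real Lie algebra elements are taken in the identity component of the preimage of $G(\R)$. This component commutes with the preimage of the finite adelic points.

We pull back a height $\|\cdot\|$ from $G(\bA)$ to $\wt G$, and put $\|h\|_H=\inf_{\gamma\in H(\Q)}\|\gamma h\|$. A function on $[H]$ is rapidly decreasing if it is $O(\|h\|_H^{-r})$ for all $r$.

Fix a minimal parabolic subgroup $P_0$ of $G$, with unipotent radical $N_0$ and a maximal split torus $A_0\subset P_0$. Give the real Lie algebra $\fa_0$ of $A_0$ an inner product invariant under the Weyl group $W_G$, and use it to identify $\fa_0$ with its dual. For a standard parabolic subgroup $P=M_PN_P$ put $[G]_P=M_P(\Q)N_P(\bA)\bs\wt G$. Let $H_P:[G]_P\to\fa_P$ be the Harish-Chandra map, and put $e_\nu=e^{\langle\nu,H_P\rangle}$.

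Let $\fa^+\subset\fa$ be a closed Weyl chamber for $H$. By reduction theory there is a compact set $\Omega_0$ with
\begin{equation}\label{eq:siegel}
 \wt H=H(\Q)\exp(\fa^+)\Omega_0 .
\end{equation}

\subsection{Spaces of functions}
Each of $\cS(\wt G)$, $\omega$ and $\cS$ is a union of Fr\'echet spaces, obtained by bounding the support and the level at the finite places. We call them \emph{steps}. Each step is a smooth representation of moderate growth of the connected real group. The steps of $\cS$ are completed projective tensor products of steps of the two factors. Continuity means continuity on each step, and the Banach--Steinhaus and closed graph theorems are applied to steps.

We write $\rR$ for right translation and its derivatives, and $\rL_X\varphi(h)=\frac{\mathrm d}{\mathrm dt}\varphi(\exp(tX)h)|_{t=0}$. Let $\cT([H],B)$ be the space of smooth functions $\varphi:[H]\to B$ which are right invariant under a compact open subgroup at the finite places and satisfy $|\rR(u)\varphi(h)|\ll_u\|h\|^{C}$ for all $u\in\cU(\fh)$, with $C$ independent of $u$.

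\subsection{The fan and the exponents}\label{ss:fan}
Conjugate each of the two projections of $A$ into $A_0$ by an element of $G(\Q)$. This gives linear maps $j_1,j_2:\fa\to\fa_0$, and $\Delta=\bigcup_{w\in W_G}\ker(j_1-wj_2)$. Fix a faithful self-dual representation $Y$ of $H$. Let $\Psi\subset\fa^*$ be the finite set consisting of
\begin{itemize}
\item the weights of $A$ on $\bg$ and on $S$;
\item the weights of $A$ on $Y$ and their differences;
\item the coordinates, in a fixed basis of $\fa_0$, of the maps $j_1-wj_2$ for $w\in W_G$.
\end{itemize}
A \emph{facet} is a nonempty subset of $\fa$ defined by prescribing the sign ($+$, $0$ or $-$) of every element of $\Psi$. We write $\lambda\preceq\mu$ if $\lambda$ lies in the closure of the facet of $\mu$. In that case each element of $\Psi$ either vanishes at $\lambda$ or has the same sign at $\lambda$ and $\mu$.

The set $\fa^+\cap\Delta$ is a closed union of facets. Let $\Lambda$ contain one point of each of its one-dimensional facets. Since $\Psi$ spans $\fa^*$, the closures of facets are pointed cones. So for each nonzero $\mu\in\fa^+\cap\Delta$ there is a $\lambda\in\Lambda$ with $\lambda\preceq\mu$.

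The Lie algebra of the real metaplectic group is canonically $\mf{sp}(W)(\R)\oplus i\R$. Let $i\kappa(\lambda)$ be the second component of $\mathrm d\iota(\lambda)$; it is linear in $\lambda\in\fa$. Put
\begin{equation}\label{eq:c}
 c(\lambda)=\tfrac14\bigl(|\bg_0|(\lambda)+|W|(\lambda)\bigr)+i\kappa(\lambda)
 =\tfrac12|\fh|(\lambda)+\beta(\lambda)+i\kappa(\lambda).
\end{equation}

\section{Preliminaries}\label{s:prelim}

\subsection{Cuspidal data and kernel functions}
Let $\cP_\chi([G]_P)$ be the span of the pseudo-Eisenstein series on $[G]_P$ built from cusp forms in the class $\chi$ and from compactly supported smooth functions of the split center. We use the following facts from Langlands' theory, which~\cite[I.3, II.1, II.2]{MW} develops for covers.
\begin{enumerate}
\item[(C1)] The elements of $\cP_\chi([G]_P)$ are rapidly decreasing, and $L^2([G]_P)$ is the Hilbert direct sum of the closures of these spaces. The orthogonal projections $p_\chi$ commute with right translations.
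\item[(C2)] The space $\cP_\chi([G]_P)$ is stable under left translation by $\exp\fa_P$ and under multiplication by $e_\nu$, for $\nu\in\fa_{P,\C}^*$. Summation over $P(\Q)\bs G(\Q)$, denoted by $E_P$, maps it into $\cP_\chi([G])$.
\item[(C3)] A continuous function of moderate growth on $[G]_P$ which is orthogonal to every $\cP_\chi([G]_P)$ is zero.
\end{enumerate}
By (C2) for imaginary $\nu$, the projection $p_\chi$ commutes with multiplication by bounded functions of $H_P$. Hence, for real $\nu$,
\begin{equation}\label{eq:commute}
 p_\chi(e_\nu\Phi)=e_\nu\,p_\chi\Phi\quad\text{if $\Phi$ and $e_\nu\Phi$ are both square integrable.}
\end{equation}

For $v\in\cS(\wt G)$ put
\[
 K_{v,P}(x,y)=\sum_{\gamma\in M_P(\Q)}\int_{N_P(\bA)}v(x^{-1}\gamma ny)\rd n,
\]
and $K_v=K_{v,G}$. There are a constant $C_0$ and a continuous seminorm $p$ such that
\begin{equation}\label{eq:Kbound}
 K_{|v|}(x,y)\le p(v)\min(\|x\|,\|y\|)^{C_0}.
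\end{equation}
Indeed, for a compact neighborhood $\Omega$ of $1$ we have $|v(g)|\le\int_\Omega F(gg')\rd g'$ for a function $F\ge0$ whose integral is bounded by a seminorm of $v$. So $K_{|v|}(x,y)$ is at most $\int F$ times the cardinality of $G(\Q)\cap y\Omega\Omega^{-1}y^{-1}$. The bound in $x$ is symmetric.

For $\Gamma\subset P(\Q)\bs G(\Q)$ define a function on $[G]_P$ by
\[
 \Phi^\Gamma_{v,y}(x)=\sum_{\gamma\in\Gamma}K_{v,P}(x,\gamma y).
\]
We omit $\Gamma$ when it is the whole set. Unfolding gives $\Phi_{v,y}(x)=\int_{[N_P]}K_v(nx,y)\rd n$.

\begin{lemma}\label{lem:L2}
There is a constant $C_1$, depending only on $G$, with the following properties.
\begin{enumerate}
\item There are $u_1,\dots,u_k\in\cU(\fg)$ such that for all smooth vectors $\Phi\in L^2([G]_P)$ of a given level,
\[
 \sum_\chi|p_\chi\Phi(x)|\ll\|x\|^{C_1}\sum_i\|\rR(u_i)\Phi\|_{L^2},\qquad\sum_\chi p_\chi\Phi(x)=\Phi(x).
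\]
\item For $\nu\in\fa_P^*$ and $u\in\cU(\fg)$ there is a continuous seminorm $p$ such that
\[
 \|\rR(u)(e_\nu\Phi^\Gamma_{v,y})\|_{L^2}\le p(v)\|y\|^{C_1}\Bigl(\sum_{\gamma\in\Gamma}e_{2\nu}(\gamma y)\Bigr)^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A parametrix for an elliptic operator, as in~\cite[Section~4]{Art}, gives $u_i$ and $\xi_i\in C_c(\wt G)$ with $\Phi=\sum_i\rR(\xi_i)\rR(u_i)\Phi$ for all $\Phi$ of the given level. Therefore
\[
 p_\chi\Phi(x)=\sum_i\bigl\langle p_\chi\rR(u_i)\Phi,\ p_\chi\overline{K_{\xi_i,P}(x,\cdot)}\bigr\rangle_{L^2}.
\]
The function $K_{\xi_i,P}(x,\cdot)$ has bounded $L^1$-norm, and is $O(\|x\|^{C_0})$ by~\eqref{eq:Kbound}. Both claims follow from the Cauchy--Schwarz inequality and Parseval's identity.

(2) Right derivatives of $e_\nu$ are $O(e_\nu)$, and a right derivative of $\Phi^\Gamma_{v,y}$ amounts to a derivative of $v$. So we may take $u=1$. By~\eqref{eq:Kbound}, $\sup|\Phi^\Gamma_{v,y}|\le p(v)\|y\|^{C_0}$. Moreover
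\[
 \int_{[G]_P}e_{2\nu}|\Phi^\Gamma_{v,y}|\le\sum_{\gamma\in\Gamma}\int_{\wt G}|v(g)|\,e_{2\nu}(\gamma yg^{-1})\rd g\le p'(v)\sum_{\gamma\in\Gamma}e_{2\nu}(\gamma y),
\]
because $|H_P(xg)-H_P(x)|\ll1+\log\|g\|$. Multiply the two bounds.
\end{proof}

We may now define $K_{v,P,\chi}(\cdot,y)=p_\chi K_{v,P}(\cdot,y)$ and $K_{v,\chi}=K_{v,G,\chi}$. The latter is the kernel of $p_\chi\rR(v)$. Thus $K_{v,\chi}(x,y)=\overline{K_{v^*,\chi}(y,x)}$, where $v^*(g)=\overline{v(g^{-1})}$.

\begin{lemma}\label{lem:constant}
If $\sum_{\gamma\in P(\Q)\bs G(\Q)}e_{2\nu}(\gamma y)$ converges, then
\[
 \int_{[N_P]}K_{v,\chi}(nx,y)\rd n=e_{-\nu}(x)\,p_\chi(e_\nu\Phi_{v,y})(x).
\]
\end{lemma}

\begin{proof}
Both sides are continuous of moderate growth in $x$, by Lemma~\ref{lem:L2}. Pair them with $e_\nu\xi$, where $\xi\in\cP_{\chi'}([G]_P)$. By (C2), both pairings vanish if $\chi'\ne\chi$. If $\chi'=\chi$, both equal $\langle K_v(\cdot,y),E_P(e_\nu\xi)\rangle=\langle e_\nu\Phi_{v,y},\xi\rangle$. Now apply (C3).
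\end{proof}

Let $\wt G\times\wt G$ act on $\cS(\wt G)$ by $((x,y)v)(g)=v(x^{-1}gy)$, and define
\[
 \ell:\cS(\wt G)\to B,\qquad\ell(v)=(K_{v,\chi}(1,1))_\chi .
\]
Then $\ell((x,y)v)=(K_{v,\chi}(x,y))_\chi$, so $\ell$ is $\bG(\Q)$-invariant. Lemma~\ref{lem:L2} gives, on each step,
\begin{equation}\label{eq:ellbound}
 |\ell((x,y)v)|\le p(v)(\|x\|\|y\|)^{C_1}.
\end{equation}

\subsection{Approximation by constant terms}\label{ss:types}
In this subsection $\mu$ and $\lambda$ lie in the real Lie algebra of a split torus of $\bG$. We put $a_s=\exp(s\mu)$ and $\mf b=\R\mu+\R\lambda$.

\begin{definition}
Let $\ell'$ be a continuous linear map from a smooth representation of $\exp\mf b$ to $B$, and let $Q\in\C[T]$. We say that $\ell'$ is \emph{of type $Q$} if $s\mapsto\ell'(a_sQ(\lambda)v)$ is negligible for every vector $v$. We call $\ell'$ \emph{negligible} if it is of type $1$.
\end{definition}

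Adding a negligible map does not affect the type.

\begin{lemma}\label{lem:shift}
Let $\ell',\ell''$ be two such maps and $\delta$ a complex linear form on $\mf b$. Suppose that for every $v$ there is a $v'$ with
\[
 \ell''(\exp(y)v)=e^{\delta(y)}\ell'(\exp(y)v')\quad\text{for all }y\in\mf b.
\]
If $\ell'$ is of type $Q(T)$, then $\ell''$ is of type $Q(T-\delta(\lambda))$.
\end{lemma}

\begin{proof}
Apply $Q(\partial_\lambda-\delta(\lambda))$ to this identity and put $y=s\mu$.
\end{proof}

Let $\mf u\subset\bg$ be the Lie algebra of a unipotent subgroup $U$, with $\zeta([\mf u,\mf u])=0$. Then $\psi_\zeta(\exp X)=\psi(\zeta(X))$ is a character of $[U]$, and we put
\[
 \ell_{\mf u}(v)=\int_{[U]}\ell(uv)\psi_\zeta(u)\rd u .
\]
The next lemma holds, with the same proof, when $\zeta$ is replaced by $0$.

\begin{lemma}\label{lem:average}
Let $\mf u\subset\mf u'$ be Lie algebras of unipotent subgroups, with $[\mf u',\mf u']\subset\mf u\cap\ker\zeta$. Suppose that $\mf u'=\mf u\oplus\mf z$, where $\mf z\subset\ker\zeta$ lies in the sum of the positive eigenspaces of $\ad\mu$. Then $\ell_{\mf u}-\ell_{\mf u'}$ is negligible.
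\end{lemma}

\begin{proof}
The function $F_s(Z)=\ell_{\mf u}(\exp(Z)a_sv)$ on $\mf z(\bA)$ is invariant under $\mf z(\Q)$, and under a compact open subgroup at the finite places which does not depend on $s$. It is therefore a function on a fixed compact real torus. Its value at $0$ is $\ell_{\mf u}(a_sv)$ and its mean is $\ell_{\mf u'}(a_sv)$. For every $k\ge1$, the difference of these is bounded by a constant times the supremum of the derivatives of order $k$. These derivatives are
\[
 \ell_{\mf u}\bigl(\exp(Z)a_s\cdot\Ad(a_s^{-1})(Z_1\cdots Z_k)v\bigr),\qquad Z_i\in\mf z(\R).
\]
By~\eqref{eq:ellbound} they are $O(e^{Cs-k\varepsilon s})$, with $C$ and $\varepsilon>0$ independent of $k$.
\end{proof}

Let $\mf n$ be the sum of the positive eigenspaces of $\ad\mu$ in $\bg$, or in $\fg\oplus0$. Filtering $\mf n$ by the eigenvalues and applying the lemma repeatedly with the trivial character, we find that
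\begin{equation}\label{eq:approx}
 v\mapsto\ell(v)-\int_{[\exp\mf n]}\ell(nv)\rd n\quad\text{is negligible.}
\end{equation}

\subsection{Flat functions}
Let $\mu\in\fa$ be nonzero. A smooth function $\varphi:\wt H\to B$ is \emph{flat along $\mu$} if, for every $u\in\cU(\fh)$, every $r>0$ and every compact $\Omega\subset\wt H$, there is a neighborhood $O$ of $\mu$ in $\fa$ such that
\[
 |\rR(u)\varphi(\exp(s\mu')g)|\ll e^{-rs},\qquad s\ge0,\ \mu'\in O,\ g\in\Omega .
\]
The neighborhood is allowed to depend on $r$. Flatness is preserved by right derivatives, and by multiplication by a scalar function all of whose derivatives have polynomial growth. It is also preserved by $\rL_X$, since $\rL_X\varphi(h)=(\rR(\Ad(h^{-1})X)\varphi)(h)$.

\begin{lemma}\label{lem:flat}
We have the following.
\begin{enumerate}
\item If a continuous linear map $\ell':\cS\to B$ is negligible along $\exp(s\mu)$, then $h\mapsto\ell'(hf)$ is flat along $\mu$ for every $f\in\cS$.
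\item If $\varphi\in\cT([H],B)$ and $X$ lies in the sum of the positive eigenspaces of $\ad\mu$ on $\fh_\C$, then $\rL_X\varphi$ is flat along $\mu$.
\item A function on $[H]$ which is flat along every nonzero $\mu\in\fa^+$ is rapidly decreasing.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The vectors $guf$, for $g\in\Omega$, form a bounded subset of one step. By the Banach--Steinhaus theorem there is a continuous seminorm $p$ on that step with $|\ell'(\exp(s\mu)f')|\le e^{-(r+1)s}p(f')$ for all $s\ge0$ and all $f'$. By moderate growth, $p(\exp(y)f')\le e^{C|y|}p'(f')$ for $y\in\fa$. Take $y=s(\mu'-\mu)$ with $|\mu'-\mu|<1/C$.

(2) We may assume that $X$ is rational, of weight $\varpi$ under $A$, with $\varpi(\mu)>0$. Since $\rR(u)$ commutes with $\rL_X$, we may take $u=1$. For $h\in\exp(\fa)\Omega$, the function $t\mapsto\varphi(\exp(tX)h)$ is periodic, with a period depending only on $X$, $\Omega$ and the level of $\varphi$. Its first derivative is thus bounded by a constant times the supremum of its $k$-th derivative. For $h=\exp(s\mu')g$ and $\mu'$ near $\mu$, the latter is $O(e^{Cs-ks\varpi(\mu')})$, with $C$ independent of $k$.

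(3) Given $r$, cover the unit sphere of $\fa^+$ by finitely many of the neighborhoods $O$, and use~\eqref{eq:siegel}.
\end{proof}

\subsection{A height function}
Choose a rational basis of $Y$ consisting of weight vectors for $A$. For $\eta\in Y(\bA)$ let $\|\eta\|$ be the product of the local maximum norms in this basis. Fix a nonzero $\xi\in C_c^\infty(\wt H)$ with $\xi\ge0$, and put
\[
 \hgt_0(h)=\sup_{\eta\in Y(\Q)\setminus\{0\}}\|h^{-1}\eta\|^{-1},\qquad\hgt=\rR(\xi)\hgt_0 .
\]
These are functions on $[H]$. Let $m(y)$ be the largest eigenvalue of $y\in\fa$ on $Y$. As $Y$ is faithful and self-dual, $m(y)\gg|y|$.

\begin{lemma}\label{lem:height}
Let $\Omega\subset\wt H$ be compact.
\begin{enumerate}
\item We have $\hgt(\exp(y)g)\asymp e^{m(y)}$ for $y\in\fa$ and $g\in\Omega$. Also $|\rR(u)\hgt|\ll_u\hgt$.
\item Let $\mu\ne0$ and $\lambda\preceq\mu$. Then $(\rL_\lambda-m(\lambda))\hgt$ vanishes at $\exp(s\mu')g$ for all $g\in\Omega$, all $\mu'$ near $\mu$ and all sufficiently large $s$.
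\end{enumerate}
\end{lemma}

\begin{proof}
If $\eta\in Y(\Q)$ has a nonzero coordinate of weight $\varpi$, the product formula gives
\begin{equation}\label{eq:product}
 \|\exp(-y)\eta\|^{-1}\le e^{\varpi(y)},
\end{equation}
with equality for basis vectors. Thus $\hgt_0(\exp y)=e^{m(y)}$. Moreover $\hgt_0(hg)\asymp\hgt_0(h)$ for $g$ in a compact set. This proves (1).

Let $Y^\mu$ be the sum of the weight spaces with $\varpi(\mu)=m(\mu)$. For $\mu'$ near $\mu$, all other weights satisfy $\varpi(\mu')\le m(\mu')-\varepsilon$. By~\eqref{eq:product}, once $s$ is large, the supremum defining $\hgt_0(\exp(s\mu')g)$ may be restricted to $Y^\mu(\Q)$. Since $\Psi$ contains the differences of the weights, $\lambda$ acts on $Y^\mu$ by the scalar $m(\lambda)$. Enlarging $\Omega$, we obtain $\hgt_0(\exp(t\lambda)h)=e^{tm(\lambda)}\hgt_0(h)$ for $|t|\le1$ and $h\in\exp(s\mu')\Omega\operatorname{supp}\xi$. This gives (2).
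\end{proof}

\subsection{The regularized integral}
Let $\mf t\supset\fa$ be a Cartan subalgebra of $\fh_\C$, with Weyl group $W_H$. Choose positive roots for which $\fa^+$ is dominant, and let $\rho$ be their half sum. For $\lambda\in\fa^+$ we have $\rho(\lambda)=\frac14|\fh|(\lambda)$. For $x\in\C$, let $z_\lambda(x)\in\cZ(\fh)$ be the element whose image under the Harish-Chandra isomorphism is
\[
 \prod_{\lambda'\in W_H\lambda}(x-\rho(\lambda)-\lambda')\in\operatorname{Sym}(\mf t)^{W_H}.
\]
Let $\mf m_\lambda$ and $\mf n_\lambda$ be the zero part and the positive part of $\ad\lambda$ on $\fh_\C$. We claim that
\begin{equation}\label{eq:ideal}
 z_\lambda(x)\in\mf n_\lambda\,\cU(\fh)+(\lambda-x)\,\cU(\fh).
\end{equation}
Modulo $\mf n_\lambda\cU(\fh)$, the element $z_\lambda(x)$ is congruent to an element of $\cZ(\mf m_\lambda)$. The Harish-Chandra image of the latter is obtained from the above product by the shift $X\mapsto X-\frac12\tr(\ad X|\mf n_\lambda)$ on $\mf t$. This shift turns the factor with $\lambda'=\lambda$ into $x-\lambda$. The product of the other factors is invariant under the Weyl group of $\mf m_\lambda$. So that element is divisible by $\lambda-x$ in $\cZ(\mf m_\lambda)$, which proves~\eqref{eq:ideal}.

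Define
\[
 z(\sigma)=\prod_{\lambda\in\Lambda}z_\lambda\bigl(c(\lambda)-\sigma m(\lambda)\bigr),\qquad b(\sigma)=\epsilon(z(\sigma)).
\]
The trivial representation has infinitesimal character $\rho$. Hence, by~\eqref{eq:c},
\begin{equation}\label{eq:b}
 b(\sigma)=\prod_{\lambda\in\Lambda}\ \prod_{\lambda'\in W_H\lambda}\bigl(\beta(\lambda)+i\kappa(\lambda)+\rho(\lambda-\lambda')-\sigma m(\lambda)\bigr).
\end{equation}
This polynomial is nonzero, as $m(\lambda)>0$. Since $\rho(\lambda-\lambda')\ge0$, we have $b(0)\ne0$ when $\cD$ is positive. In that case we put
\begin{equation}\label{eq:z}
 z=z(0)/b(0).
\end{equation}

\begin{prop}\label{prop:reg}
Let $k\in\cT([H],B)$. Assume that, for each nonzero $\mu\in\fa^+$,
\begin{enumerate}
\item[(a)] if $\mu\notin\Delta$, then $k$ is flat along $\mu$;
\item[(b)] if $\mu\in\Delta$ and $\lambda\preceq\mu$, then $(\rL_\lambda-c(\lambda))k$ is flat along $\mu$.
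\end{enumerate}
Then $\rR(z(\sigma))(k\hgt^{-\sigma})$ is rapidly decreasing, locally uniformly in $\sigma\in\C$. For $\Re\sigma$ large,
\begin{equation}\label{eq:continuation}
 b(\sigma)\int_{[H]}k\hgt^{-\sigma}=\int_{[H]}\rR(z(\sigma))(k\hgt^{-\sigma}),
\end{equation}
and the right hand side is an entire function with values in $B$.
\end{prop}

\begin{proof}
Put $\varphi_\sigma=k\hgt^{-\sigma}$. By Lemma~\ref{lem:height}(1) it lies in $\cT([H],B)$. All estimates below are locally uniform in $\sigma$. By Lemma~\ref{lem:flat}(3), it suffices to show that $\rR(z(\sigma))\varphi_\sigma$ is flat along each nonzero $\mu\in\fa^+$. For $\mu\notin\Delta$ this follows from (a).

Let $\mu\in\Delta$, and choose $\lambda\in\Lambda$ with $\lambda\preceq\mu$. By (b), Lemma~\ref{lem:height}(2) and the Leibniz rule, the function $(\rL_\lambda-c(\lambda)+\sigma m(\lambda))\varphi_\sigma$ is flat along $\mu$. A root which is positive on $\lambda$ is positive on $\mu$. So $\rL_X\varphi_\sigma$ is flat along $\mu$ for $X\in\mf n_\lambda$, by Lemma~\ref{lem:flat}(2).

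Put $\rL(X_1\cdots X_j)=\rL_{X_j}\cdots\rL_{X_1}$. The set of $u\in\cU(\fh)$ for which $\rL(u)\varphi_\sigma$ is flat along $\mu$ is then a right ideal. By~\eqref{eq:ideal} it contains $z(\sigma)$. Since $H$ is connected, $z(\sigma)$ is fixed by $\Ad\wt H$, so $\rL(z(\sigma))=\rR(z(\sigma))$. This proves the rapid decay, and shows that the right hand side of~\eqref{eq:continuation} is entire.

For $\Re\sigma$ large, $\varphi_\sigma$ and all its right derivatives are integrable, by~\eqref{eq:siegel} and Lemma~\ref{lem:height}(1). Invariance of the measure then gives~\eqref{eq:continuation}.
\end{proof}

\section{Asymptotics of the kernel functions}\label{s:asymp}

Throughout this section we fix a nonzero $\mu\in\fa$ and some $\lambda\preceq\mu$, and use the notation of Subsection~\ref{ss:types}. To treat both cases at once, for $x\in\C$ we put
\[
 Q_x(T)=T-x\ \text{ if }\mu\in\Delta,\qquad Q_x(T)=1\ \text{ if }\mu\notin\Delta .
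\]

\subsection{The automorphic kernel}

\begin{prop}\label{prop:kernel}
The map $\ell$ is of type $Q_x$, with $x=\frac14|\bg|(\lambda)$.
\end{prop}

\begin{proof}
As $\ell$ is $\bG(\Q)$-invariant, we may conjugate $\mu$ and $\lambda$ simultaneously by $\bG(\Q)$. We thus assume that $\mu=(\mu_1,\mu_2)$, with $\mu_1,\mu_2\in\fa_0$ dominant. The case $\mu\in\Delta$ becomes $\mu_1=\mu_2$. In that case the definition of $\Psi$ lets us also arrange that $\lambda=(\lambda_0,\lambda_0)$, with $\lambda_0$ in the closure of the Weyl facet of $\mu_1$. By the symmetry of $K_{v,\chi}$ we may suppose that $|\mu_1|\ge|\mu_2|$.

Let $P$ be the standard parabolic subgroup defined by $\mu_1$. Put $x_s=\exp(s\mu_1)$ and $y_s=\exp(s\mu_2)$. By~\eqref{eq:approx}, $\ell(a_sv)$ differs by a negligible function from
\[
 I(s)=\Bigl(\int_{[N_P]}K_{v,\chi}(nx_s,y_s)\rd n\Bigr)_\chi .
\]
If $\mu_1\ne\mu_2$, let $\Gamma=P(\Q)\bs G(\Q)$ and $I_0(s)=0$. If $\mu_1=\mu_2$, let $\Gamma$ be the set of nontrivial cosets and $I_0(s)=(K_{v,P,\chi}(x_s,y_s))_\chi$. We show that $I-I_0$ is negligible.

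Fix $\nu_0\in\fa_P^*$ so dominant that the Eisenstein series $\sum_{\gamma\in P(\Q)\bs G(\Q)}e_{2\nu_0}(\gamma y)$ converges. It has moderate growth in $y$~\cite[II.1.5]{MW}. For $w\in W_G$, the function $n\mapsto\langle\mu_1,H_{P_0}(wn)\rangle$ is bounded above on $N_0(\bA)$, since $\mu_1$ is dominant. Hence, for $\gamma\in P_0(\Q)wN_0(\Q)$,
\[
 \langle\mu_1,H_P(\gamma y_s)\rangle\le s\langle\mu_1,w\mu_2\rangle+O(1).
\]
By the Cauchy--Schwarz inequality, $\langle\mu_1,w\mu_2\rangle<|\mu_1|^2$ unless $w\mu_2=\mu_1$. That equality forces $\mu_1=\mu_2$ and $\gamma\in P(\Q)$. So there is an $\varepsilon>0$ with
\begin{equation}\label{eq:gap}
 \langle\mu_1,H_P(\gamma y_s)\rangle\le s(|\mu_1|^2-\varepsilon)+O(1),\qquad\gamma\in\Gamma,\ s\ge0 .
\end{equation}
Take $\nu=\nu_0+r\mu_1$ with $r>0$. By Lemma~\ref{lem:constant} and~\eqref{eq:commute},
\[
 I(s)-I_0(s)=e^{-s\langle\nu,\mu_1\rangle}\bigl(p_\chi(e_\nu\Phi^\Gamma_{v,y_s})(x_s)\bigr)_\chi .
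\]
By Lemma~\ref{lem:L2} and~\eqref{eq:gap}, its norm is $O(e^{Cs-r\varepsilon s})$, with $C$ independent of $r$. Thus $I-I_0$ is negligible, which settles the case $\mu\notin\Delta$.

Suppose now that $\mu_1=\mu_2$. We have shown that $\ell$ differs by a negligible map from $\ell^P(v)=(K_{v,P,\chi}(1,1))_\chi$. For $a\in\exp\fa_P$ we have $K_{v,P}(ax,ay)=\delta_P(a)K_{v,P}(x,y)$, where $\delta_P$ is the modulus character. By (C2), $p_\chi$ commutes with left translation by $a$. Therefore $\ell^P((a,a)v)=\delta_P(a)\ell^P(v)$. Finally $\log\delta_P(\exp\lambda_0)=\frac12|\fg|(\lambda_0)=\frac14|\bg|(\lambda)$.
\end{proof}

\subsection{Fourier coefficients}
Let $\bg_{j,d}$ be the subspace of $\bg_j$ on which $\ad\mu$ acts by $d\in\R$. It is a sum of weight spaces of $A$, hence rational. The form $\zeta$ vanishes on every $\bg_{j,d}$ except $\bg_{2,0}$. Since $\lambda\preceq\mu$, the algebra $\mf b$ acts trivially on each $\bg_{j,0}$. Fix a rational Lagrangian $\mf l\subset\bg_{1,0}$ and put
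\[
 L_1=\mf l\oplus\bigoplus_{d>0}\bg_{1,d},\qquad\mf v=L_1\oplus\bg_{\ge2}.
\]
The space $L_1$ is a Lagrangian of $\bg_1$.

\begin{prop}\label{prop:fourier}
The map $\ell_{\mf v}$ is of type $Q_x$, with
\[
 x=\tfrac14|\bg|(\lambda)-\tfrac12\sum_{j\ge2}|\bg_j|(\lambda)=\tfrac14|\bg_0|(\lambda)+\tfrac12|\bg_1|(\lambda).
\]
\end{prop}

\begin{proof}
The two expressions agree because $\bg_{-j}$ is dual to $\bg_j$. For $t>0$, give $\bg_{j,d}$ the degree $j+td$, and put
\[
 \mf v_t=\mf l\oplus\bigoplus_{j+td>1}\bg_{j,d},\qquad\mf w_t^\pm=\bigoplus_{j+td=1,\ \pm d>0}\bg_{j,d}.
\]
For small $t$ we have $\mf v_t=\mf v$. The space $\mf v_t$ changes at finitely many values of $t$. At such a value it passes from $\mf v_t\oplus\mf w_t^-$, just before, to $\mf v_t\oplus\mf w_t^+$, just after. We first find the type for large $t$, and then descend through these values.

\emph{Step 1: large $t$.} Here $\mf v_t=\mf n\oplus\mf u_0$, where $\mf n$ is the positive part of $\ad\mu$ on $\bg$ and $\mf u_0=\mf l\oplus\bigoplus_{j\ge2}\bg_{j,0}$. The group $U_0=\exp\mf u_0$ commutes with $\exp\mf b$. Thus $\ell_{\mf v_t}(av)=\ell_{\mf n}(av')$ for $a\in\exp\mf b$, where $v'$ is the integral of $\psi_\zeta(u)uv$ over a relatively compact fundamental domain for $[U_0]$. By~\eqref{eq:approx}, Lemma~\ref{lem:shift} and Proposition~\ref{prop:kernel}, $\ell_{\mf v_t}$ is of type $Q_x$ with $x=\frac14|\bg|(\lambda)$.

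\emph{Step 2: averaging at a critical value.} Fix $t$ and write $\mf w^\pm=\mf w_t^\pm$. Brackets in $\mf w^-\oplus\mf v_t\oplus\mf w^+$ have degree at least $2$, so they lie in $\mf v_t$. Every rational subspace between $\mf v_t$ and this sum is therefore the Lie algebra of a unipotent subgroup. For the form $\zeta([X,X'])$ on this sum, $\mf v_t$ lies in the radical and $\mf w^\pm$ are isotropic.

If $\bg_{j,d}\subset\mf w^-$, then $j>1$, so $\ad\mathsf f$ is injective on $\bg_{j,d}$. Its image lies in $\bg_{j-2,d}$, which is dual to $\bg_{2-j,-d}\subset\mf w^+$. Hence the pairing between $\mf w^-$ and $\mf w^+$ has no kernel in $\mf w^-$. Let $\mf z$ be its kernel in $\mf w^+$, and put
\[
 \mf c=\mf v_t\oplus\mf z,\qquad\mf u^-=\mf c\oplus\mf w^-,\qquad\mf u^+=\mf v_t\oplus\mf w^+ .
\]
Then $\mf w^-$ and $\mf u^+/\mf c$ are in perfect duality. By Lemma~\ref{lem:average}, the difference $\ell_{\mf v_t\oplus\mf w^-}-\ell_{\mf u^-}$ is negligible.

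\emph{Step 3: root exchange.} Let $U^+=\exp\mf u^+$. For $X\in\mf w^-(\bA)$ and $u\in U^+(\bA)$, a comparison of degrees gives
\begin{equation}\label{eq:conj}
 \psi_\zeta(\exp(X)u\exp(-X))=\psi_\zeta(u)\,\psi(\zeta([X,\log u])).
\end{equation}
The smooth function $u\mapsto\psi_\zeta(u)\ell_{\mf c}(uv)$ descends to the compact abelian group $[\mf u^+/\mf c]$. By~\eqref{eq:conj} and the $\bG(\Q)$-invariance of $\ell$, its Fourier coefficients are the values $\ell_{\mf u^+}(\exp(X)v)$, for $X\in\mf w^-(\Q)$. Hence
\begin{equation}\label{eq:fourier}
 \ell_{\mf c}(v)=\sum_{X\in\mf w^-(\Q)}\ell_{\mf u^+}(\exp(X)v).
\end{equation}

By the Dixmier--Malliavin theorem~\cite{DM}, $v$ is a finite sum $\sum_i\int_{U^+(\bA)}\xi_i(u)uv_i\rd u$, with $\xi_i\in C_c^\infty(U^+(\bA))$ and $v_i\in\cS(\wt G)$. Any $a\in\exp\mf b$ normalizes $U^+$ and fixes $\zeta$. So~\eqref{eq:conj} gives
\[
 \ell_{\mf u^+}(a\exp(X)v)=\sum_i\widehat\xi_i(X)\,\ell_{\mf u^+}(a\exp(X)v_i),
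\]
where
\[
 \widehat\xi_i(X)=\int_{U^+(\bA)}\xi_i(u)\psi_\zeta(u)^{-1}\psi(-\zeta([X,\log u]))\rd u .
\]
The $\widehat\xi_i$ are Schwartz functions on $\mf w^-(\bA)$, and they do not depend on $a$. In particular $\ell_{\mf u^+}(a\exp(X)v)$ is absolutely integrable in $X$. The integral $v'=\sum_i\int\widehat\xi_i(X)\exp(X)v_i\rd X$ converges in $\cS(\wt G)$. Integrating~\eqref{eq:fourier} over $[\mf w^-]$, we obtain for $a=\exp y$
\[
 \ell_{\mf u^-}(av)=\int_{\mf w^-(\bA)}\ell_{\mf u^+}(\exp(X)av)\rd X
 =e^{\tr(y|\mf w^-)}\int_{\mf w^-(\bA)}\ell_{\mf u^+}(a\exp(X)v)\rd X
 =e^{\tr(y|\mf w^-)}\ell_{\mf u^+}(av').
\]

\emph{Step 4: conclusion.} By Steps 2 and 3 and Lemma~\ref{lem:shift}, crossing $t$ downwards adds $\tr(\lambda|\mf w_t^-)$ to $x$. The direct sum of all the $\mf w_t^-$ is $\bigoplus_{j\ge2,\,d<0}\bg_{j,d}$. Each $\bg_j$ is a self-dual representation of $H$, being isomorphic to $\bg_{-j}$ through a power of $\ad\mathsf f$. Since $\lambda\preceq\mu$, the trace of $\lambda$ on $\bigoplus_{d<0}\bg_{j,d}$ is therefore $-\frac12|\bg_j|(\lambda)$.
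\end{proof}

\subsection{Theta functions}
Define a continuous linear map $\Pi:\cS\to B$ by
\[
 \Pi(f)=\int_{[N]}(\ell\otimes\theta)(nf)\rd n .
\]
Then $\Pi(hf)=(k_{f,\chi}(h))_\chi$.

\begin{prop}\label{prop:theta}
The map $\Pi$ is of type $Q_{c(\lambda)}$.
\end{prop}

\begin{proof}
Complete $L_1$ to a $\mf b$-stable polarization $\bg_1=L_1\oplus L_1^\vee$. In the same way, choose a polarization $S=L_2\oplus L_2^\vee$ which extends a polarization $L_0\oplus L_0^\vee$ of the kernel of $\mu$, with the positive eigenspaces of $\mu$ in $L_2$ and the negative ones in $L_2^\vee$. Realize $\omega$ on $\cS(L_1^\vee(\bA)\times L_2^\vee(\bA))$. Then $\theta$ is the sum over rational points, $N(\bA)$ acts in the first variable only, and for $y\in\mf b$
\[
 \omega(\exp y)\phi(X)=e^{i\kappa(y)+\frac12\tr(y|L_1\oplus L_2)}\phi(\exp(-y)X).
\]

Let $f=v\otimes\phi_1\otimes\phi_2$. Evaluation at $0\in L_1^\vee$ transforms under $\exp\mf v(\bA)$ by $\psi_\zeta$, and $\exp L_1^\vee$ is a set of representatives for $\exp\mf v\bs N$. Unfolding the sum over $L_1^\vee(\Q)$ thus gives
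\[
 \Pi(f)=\int_{L_1^\vee(\bA)}\phi_1(X)\ell_{\mf v}(\exp(X)v)\rd X\cdot\sum_{X'\in L_2^\vee(\Q)}\phi_2(X').
\]
Let $\Pi^0$ be given by the same formula, with the last sum restricted to $L_0^\vee(\Q)$. The sum of $\phi_2(a_s^{-1}X')$ over the remaining $X'$ is negligible, because $a_s^{-1}$ expands the negative eigenspaces. The other factors grow at most exponentially in $s$. Hence $(\Pi-\Pi^0)(a_sf)$ is negligible.

A change of variables in $X$ gives
\[
 \Pi^0(\exp(y)f)=e^{i\kappa(y)+\frac12\tr(y|L_2)-\frac12\tr(y|L_1)}\,\ell_{\mf v}(\exp(y)v'),
\]
where
\[
 v'=\sum_{X'\in L_0^\vee(\Q)}\phi_2(X')\cdot\int_{L_1^\vee(\bA)}\phi_1(X)\exp(X)v\rd X .
\]
We have $\tr(\lambda|L_1)=\frac12|\bg_1|(\lambda)$ and $\tr(\lambda|L_2)=\frac12|S|(\lambda)$. By Proposition~\ref{prop:fourier} and Lemma~\ref{lem:shift}, the restriction of $\Pi$ to the algebraic tensor product is of type $Q_x$, where
\[
 x=\tfrac14|\bg_0|(\lambda)+\tfrac12|\bg_1|(\lambda)-\tfrac14|\bg_1|(\lambda)+\tfrac14|S|(\lambda)+i\kappa(\lambda)=c(\lambda).
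\]

Finally, fix $r$ and a step in each of the three factors. The continuous trilinear maps
\[
 (v,\phi_1,\phi_2)\mapsto e^{rs}\,\Pi\bigl(a_sQ_{c(\lambda)}(\lambda)(v\otimes\phi_1\otimes\phi_2)\bigr),\qquad s\ge0,
\]
are pointwise bounded. By the Banach--Steinhaus theorem they are equicontinuous. The bound therefore extends to the completed tensor product.
\end{proof}

\section{The coarse spectral expansion}\label{s:spec}

Put $\mathbf k_f(h)=\Pi(hf)=(k_{f,\chi}(h))_\chi$. By Lemma~\ref{lem:L2}(1), the sum of its coordinates is $k_f(h)$. Theta functions have uniform moderate growth. Together with~\eqref{eq:ellbound}, this gives $|\mathbf k_f(h)|\le p(f)\|h\|^C$ on each step, for some continuous seminorm $p$. Since $\rR(u)\mathbf k_f=\mathbf k_{uf}$, we have $\mathbf k_f\in\cT([H],B)$.

\begin{theorem}\label{thm:spec}
We have the following.
\begin{enumerate}
\item The function $b(\sigma)(Z_\chi(f,\sigma))_\chi$ extends to an entire function with values in $B$, and the sum of its coordinates continues $b(\sigma)Z(f,\sigma)$. It depends continuously on $f\in\cS$, for the topology of locally uniform convergence.
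\item For each $r$, the expression $\sup_h\|h\|_H^r\sum_\chi|k_{z(0)f,\chi}(h)|$ is a continuous seminorm on $\cS$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:flat}(1) to the map $f\mapsto\Pi(Q_{c(\lambda)}(\lambda)f)$, which is negligible by Proposition~\ref{prop:theta}. As $\Pi(\lambda hf)=\rL_\lambda\mathbf k_f(h)$, the function $\mathbf k_f$ satisfies both hypotheses of Proposition~\ref{prop:reg}. This gives the continuation in (1) and the finiteness in (2). The assertion on the sum holds for $\Re\sigma$ large by Fubini's theorem, hence everywhere.

On a given step, the value at each $\sigma$ in some right half-plane is continuous in $f$. By the identity theorem, the map from that step to the Fr\'echet space of entire $B$-valued functions has a closed graph. So it is continuous. The continuity in (2) follows from the Banach--Steinhaus theorem.
\end{proof}

\section{The coarse geometric expansion}\label{s:geom}

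\subsection{Geometric models}
Put $\Theta(f)=\sum_{\gamma\in G(\Q)}\theta(f(\gamma))$, so that $k_f(h)=\int_{[N]}\Theta(nhf)\rd n$.

\begin{definition}\label{def:model}
A \emph{geometric model} consists of a vector space $V$, a topological isomorphism $\cS\simeq\cS(\wt G\times V(\bA))$, and an algebra $\cO$ of regular functions on $X=G\times V$, such that
\begin{enumerate}
\item $\Theta(f)=\sum_{x\in X(\Q)}f(x)$;
\item for all $d$, all $q\in\cO^d$ and all $u\in C_c^\infty(\bA^d)$, multiplication by $u\circ q$ commutes with $\wt R$.
\end{enumerate}
Two points of $X(\Q)$ are equivalent if every element of $\cO$ takes the same value on them. Let $\cA$ be the set of classes. For $\alpha\in\cA$ put
\[
 \Theta_\alpha(f)=\sum_{x\in\alpha}f(x),\qquad k_{f,\alpha}(h)=\int_{[N]}\Theta_\alpha(nhf)\rd n .
\]
\end{definition}

Lemma~\ref{lem:cutoff} below shows that $\Theta_\alpha$ is $R(\Q)$-invariant, so $k_{f,\alpha}$ is a well-defined function on $[H]$. Clearly $\sum_\alpha k_{f,\alpha}=k_f$.

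Every datum has a geometric model: take a Schr\"odinger model of $\omega$, and $\cO=\Q[G]^R$. This is the natural choice when $W=0$. The following construction gives a finer model for Fourier--Jacobi periods. It is a coordinate-free version of Liu's partial Fourier transform.

\begin{lemma}\label{lem:model}
Let $\cD=\cD_1\times\cD_2$, so that $W=W_1\oplus W_2$. Assume the following.
\begin{itemize}
\item The action of $H_1$ on $W_1$ extends to a symplectic action of $G$. This action lifts to a homomorphism $\wt G\to\Mp(W_1)$ which is canonical on $G(\Q)$ and trivial on $N_1(\bA)$ and $N_2(\bA)$.
\item The group $H_2$, acting on $W_1$ through $G$, stabilizes a rational Lagrangian $L$ of $W$.
\end{itemize}
Let $\bar n_i\in W_i$ denote the image of $n_i\in N_i$. Let $r=(n_1h_1,n_2h_2)\in R$ act on $X=G\times W/L$ by
\[
 (g,w)\cdot r=\bigl(r_1^{-1}gr_2,\ h_2^{-1}(w+g^{-1}\bar n_1+\bar n_2)\bigr).
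\]
Then there is a geometric model with $V=W/L$ and $\cO=\Q[X]^R$.
\end{lemma}

\begin{proof}
Write $\omega=\omega_1\otimes\omega_2$, and let $\omega_G$ be the action of $\wt G$ on the first factor. Put $f^\natural(g)=\omega_G(g)^{-1}f(g)$. Since $\omega_G$ is smooth of moderate growth, $f\mapsto f^\natural$ is an automorphism of $\cS$. It preserves $\Theta$. Realize $\omega$ on $\cS((W/L)(\bA))$ and identify $f$ with the function $f^\natural$ on $\wt G\times(W/L)(\bA)$. Then condition (1) holds.

The operators $\omega_1(h_1)$ and $\omega_G(h_1)$ differ by a scalar. So, up to that scalar,
\[
 (rf)^\natural(g)=\bigl[\omega_G(g)^{-1}\omega(n_1,n_2)\omega_G(g)\bigr]\,\bigl[\omega_G(h_2)\otimes\omega_2(h_2)\bigr]\,f^\natural(r_1^{-1}gr_2).
\]
The first bracket is the action of a Heisenberg element above $g^{-1}\bar n_1+\bar n_2$. It translates by that vector and multiplies by a phase. The second bracket lies above the stabilizer of $L$. It substitutes $h_2^{-1}w$ for $w$ and multiplies by a function. Hence $(rf)^\natural(x)=e(r,x)f^\natural(x\cdot r)$, for a function $e$ independent of $f$. This implies condition (2).
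\end{proof}

\subsection{Decomposition of test functions}
We fix a geometric model. The next lemma is the argument of~\cite[Proposition~3.27 and Lemma~6.2]{BLX1}, adapted to algebras $\cO$ that need not be finitely generated.

\begin{lemma}\label{lem:cutoff}
On each step of $\cS(\wt G\times V(\bA))$ there are continuous linear operators $f\mapsto f_\alpha$, for $\alpha\in\cA$, such that the family $(f_\alpha)_\alpha$ is absolutely summable in that step, and
\[
 \Theta_\alpha(rf)=\Theta(rf_\alpha)\quad\text{for all }r\in\wt R .
\]
In particular $k_{f,\alpha}=k_{f_\alpha}$.
\end{lemma}

\begin{proof}
The ideal of $\Q[X\times X]$ generated by the functions $q(x)-q(x')$, for $q\in\cO$, is generated by finitely many of them. So there is a $q\in\cO^d$ whose fibers on $X(\Q)$ are exactly the classes $\alpha$. Choose $M\ge1$ such that $q$ maps the support of every function in the step into $\R^d\times M^{-1}\widehat\Z^d$.

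Suppose that $q(\alpha)\notin M^{-1}\Z^d$. Choose $u\in C_c^\infty(\bA^d)$ equal to $1$ at $q(\alpha)$ and zero on $\R^d\times M^{-1}\widehat\Z^d$. Then $(u\circ q)\,rf=r((u\circ q)f)=0$, so $\Theta_\alpha(rf)=0$. We put $f_\alpha=0$.

For the other classes, fix $u_\infty\in C_c^\infty(\R^d)$ equal to $1$ at $0$ and vanishing at all other points of $M^{-1}\Z^d$. Let $u_\alpha$ be the product of $u_\infty(\cdot-q(\alpha))$ and the characteristic function of $M^{-1}\widehat\Z^d$. Put $f_\alpha=(u_\alpha\circ q)f$. On $X(\Q)$, the function $u_\alpha\circ q$ is the characteristic function of $\alpha$. This gives the required identity.

The derivatives of $u_\alpha\circ q$ have polynomial growth, uniformly in $\alpha$. On the support of $f_\alpha$, the height of $x$ is at least a constant times a fixed positive power of $1+|q(\alpha)|$. Since $f$ is a Schwartz function, every seminorm of $f_\alpha$ is $O((1+|q(\alpha)|)^{-d-1})$. This is summable over the lattice $M^{-1}\Z^d$.
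\end{proof}

\subsection{Synthesis: the coarse relative trace formula}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Theorem~\ref{thm:spec}(1) proves (1) for $\bullet=\chi$ and for $\bullet$ empty. Taking constant terms in $B$, we see that $f\mapsto(J_\chi(f))_\chi$ is a continuous map $\cS\to B$ whose coordinates sum to $J(f)$. In particular $J$ is continuous.

By Lemma~\ref{lem:cutoff}, $Z_\alpha(f,\sigma)=Z(f_\alpha,\sigma)$. This proves (1) for $\bullet=\alpha$, and shows that $J_\alpha(f)=J(f_\alpha)$ is continuous in $f$. The sum $\sum_\alpha|J(f_\alpha)|$ is finite by absolute summability. It is a continuous seminorm by the Banach--Steinhaus theorem. Put $f'=\sum_\alpha f_\alpha$. Then $k_{f'}=\sum_\alpha k_{f,\alpha}=k_f$, so
\[
 J(f)=J(f')=\sum_\alpha J_\alpha(f).
\]
This proves (2).

Suppose that $k_{f,\bullet}$ is integrable. Since $\hgt$ is bounded below, the integral $Z_\bullet(f,\sigma)$ converges and is holomorphic for $\Re\sigma>0$. It tends to $\int k_{f,\bullet}$ as $\sigma\to0^+$, by dominated convergence. So its continuation is regular at $0$ and has that value there. This proves (3).
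\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Define $z$ by~\eqref{eq:z}. The spectral part of (1) is Theorem~\ref{thm:spec}(2). That result also shows that $\sup_h\|h\|_H^r|k_{zf}(h)|$ is a continuous seminorm of $f$. Since $k_{zf,\alpha}=\rR(z)k_{f,\alpha}=k_{zf_\alpha}$, the geometric part follows from Lemma~\ref{lem:cutoff}.

Assertion (2) is~\eqref{eq:continuation} at $\sigma=0$, applied to $\mathbf k_f$ and to $\mathbf k_{f_\alpha}$.

The element $z$ commutes with $\wt H$, so (2) shows that $J_\bullet$ is $\wt H$-invariant. For $n\in N(\bA)$ we have $k_{nf,\bullet}=k_{f,\bullet}$, which gives invariance under $N(\bA)$. Finally, let $J'$ be another linear form with the properties in (3). Differentiating its invariance gives $J'(zf)=\epsilon(z)J'(f)$. Hence
\[
 J'(f)=J'(zf)=\int_{[H]}k_{zf,\bullet}=J_\bullet(f).\qedhere
\]
\end{proof}

\section{Bessel and Fourier--Jacobi periods}\label{s:GGP}

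In this section $F$ is a number field, and $E$ is $F$ or a quadratic extension of it. All groups and spaces are viewed over $\Q$. The three subsections together prove Theorem~\ref{thm:C}.

The exponent of a product $\cD_1\times\cD_2$ is $\beta_1(\lambda_1)+\beta_2(\lambda_2)$. On $\Delta\setminus\{0\}$ we have $\lambda_1\ne0$. Therefore
\begin{equation}\label{eq:criterion}
 \text{$\cD_1\times\cD_2$ is positive if $\beta_1>0$ away from $0$ and $\beta_2\ge0$.}
\end{equation}

\subsection{Classical groups}
Let $V_0\subset V$ be a pair of Hermitian, skew-Hermitian, quadratic or symplectic spaces as in~\cite{GGP}, with $V_0^\perp$ split. Write $G(V)$ for the connected isometry group. Put $G=G(V)\times G(V_0)$, and embed $H_1=G(V_0)$ diagonally. In the symplectic case we take $\wt G$ to be the product of the two metaplectic double covers, and define $\iota$ through the factor which is to carry the genuine representation. In the other cases $\wt G=G(\bA)$.

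The period of~\cite{GGP} is attached to a datum $\cD_1$ whose triple lies in the Lie algebra of $G(V)$ and acts trivially on $V_0$. It acts irreducibly on $V_0^\perp$ when that space is nonzero. Up to trivial representations of $H_1$, we have the following.
\begin{itemize}
\item In the Bessel case $\dim V_0^\perp$ is odd, and $W_1=0$. The kernel of $\mathsf h$ on $V$ is the sum of $V_0$ and a line. So $\fg_0\simeq\fh_1\oplus\fh_1\oplus V_0$.
\item In the Fourier--Jacobi case $\dim V_0^\perp$ is even. The kernel of $\mathsf h$ on $V$ is $V_0$, so $\fg_0\simeq\fh_1\oplus\fh_1$. Here $W_1\simeq V_0$: it is $\fg_1$ in positive corank, and $S$ in corank zero.
\end{itemize}
In both cases~\eqref{eq:beta} gives
\[
 \beta_1=\tfrac14|V_0|,
\]
whatever the corank. This is positive away from $0$, since $H_1$ acts faithfully on $V_0$.

The complex conjugate datum $\cD_2$ has the triple $(-\mathsf e,\mathsf h,-\mathsf f)$, the opposite symplectic form and the same exponent. By~\eqref{eq:criterion}, $\cD_1\times\cD_2$ is positive. In the Fourier--Jacobi case, Lemma~\ref{lem:model} applies: $G$ acts on $W_1$ through its second factor, and $L$ is the diagonal of $W_1\oplus W_2$. The geometric side is then indexed by the invariants of $R$ on $G(V)\times G(V_0)\times V_0$.

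\begin{remark}
For the unitary Fourier--Jacobi case, take $Y=V_0\oplus V_0$ and the standard coordinates on $\fa_0$. Then $\fa^+\cap\Delta$ is the diagonal Weyl chamber, and we may take $\Lambda=\{(\lambda_k,\lambda_k)\}$. Here $k$ runs from $1$ to the Witt index of $V_0$, and $\lambda_k$ acts by $1$ on an isotropic subspace of dimension $k$, by $-1$ on a dual one, and by $0$ on their orthogonal complement. We find $\beta(\lambda_k,\lambda_k)=k[E:\Q]$. This agrees with the exponents $\underline\rho_Q$ in the proof of~\cite[Theorem~7.6]{BLX1}. It also shows that the same operator $z$ serves in every corank.
\end{remark}

\subsection{General linear groups}
Let $E/F$ be quadratic and $G=\Res_{E/F}(\GL_n\times\GL_m)$, with $n\ge m$. Liu's first datum $\cD_1$ has $H_1=\Res_{E/F}\GL_m$, embedded diagonally. Its triple lies in the first factor and has Jordan type $(n-m,1^m)$; it is zero if $n=m$. The computation above applies with $V_0$ replaced by $E^m\oplus E_m$, the sum of the standard representation and its dual. Thus $\beta_1=\frac14|E^m\oplus E_m|$.

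The second datum has $H_2=\GL_{n,F}\times\GL_{m,F}$, the zero triple, $W_2=0$, and a character $\iota$ of order at most two. As $\fg\simeq\fh_2\oplus\fh_2$, we have $\beta_2=0$. By~\eqref{eq:criterion} the product is positive.

If $n-m$ is even, then $W_1=E^m\oplus E_m$, with the symplectic form given by the trace of the natural pairing. Lemma~\ref{lem:model} applies with $L=F^m\oplus\tau F_m$, where $\tau\in E^\times$ has trace zero over $F$.

\subsection{Comparison with the truncated kernels}
It remains to identify our distributions with those of~\cite{BLX1} when $n=m$. We use the measures of that paper, and write $J'_\bullet$ for its distributions, on either the unitary or the general linear group. Here $N$ is trivial, and $k_{f,\chi}$ is the unmodified kernel of~\cite{BLX1}, multiplied by the quadratic character in the linear case.

Let $\bullet$ be $\chi$ or empty. We use two results of~\cite{BLX1} on the truncated distribution $J^T_\bullet$.
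\begin{itemize}
\item By Theorem~5.8 and Proposition~7.5 there, $J^T_\bullet(f)-\int_{[H]}F^Tk_{f,\bullet}$ tends to $0$ as $T$ tends to infinity among sufficiently positive parameters. Here $F^T$ is a characteristic function which tends pointwise to $1$.
\item By Theorem~5.10, Proposition~5.12 and Theorem~7.6 there, $J^T_\bullet(f)$ is an exponential polynomial in $T$ whose purely polynomial part is the constant $J'_\bullet(f)$. Moreover $J'_\bullet$ is continuous and invariant under our action of $\wt H$.
\end{itemize}
By Theorem~\ref{thm:B} and dominated convergence, $J^T_\bullet(zf)$ tends to $J_\bullet(f)$. If an exponential polynomial has a finite limit along a generic ray, that limit is its purely polynomial part. Therefore
\[
 J'_\bullet(f)=J'_\bullet(zf)=J_\bullet(f).
\]

For the geometric terms, the partial Fourier transforms of~\cite{BLX1}, with the algebra generated by the coordinates of the quotient map used there, form a geometric model. This is the content of~\cite[Lemmas~6.3, 6.4, 8.3 and~8.4]{BLX1}. By the proofs of~\cite[Theorems~6.6 and~8.6]{BLX1}, we have $J'_\alpha(f)=J'(f_\alpha)$, with $f_\alpha$ as in Lemma~\ref{lem:cutoff}. Hence $J'_\alpha(f)=J(f_\alpha)=J_\alpha(f)$. This completes the proof of Theorem~\ref{thm:C}.

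\end{document}
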